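\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\title{Minifolds and Diagonals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth complex projective variety of dimension $n$ is called a minifold if its derived category has a full exceptional collection of $n+1$ objects. Galkin, Katzarkov, Mellit and Shinder classified minifolds of dimension at most $3$ and Fano minifolds of dimension $4$. We give a short proof of their theorem.

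The main step is an elementary argument in the local ring of the diagonal, which shows that minifolds of every dimension are Fano. In particular the Fano hypothesis in dimension $4$ can be removed.
\end{abstract}

\maketitle

\section{Introduction.}

Beilinson \cite{Be} showed that the derived category of $\PP^n$ is generated by an exceptional collection of $n+1$ objects, and no smooth projective variety of dimension $n$ has a shorter full collection. The same length is attained on odd-dimensional quadrics (Kapranov \cite{Ka}), on the quintic del Pezzo threefold $V_5$ (Orlov \cite{Or}) and on the prime Fano threefolds $V_{22}$ of degree $22$ (Kuznetsov \cite{Ku96}).

Galkin, Katzarkov, Mellit and Shinder \cite{GKMS} gave the name {\it\bfseries minifold} to a smooth complex projective variety of dimension $n$ with a full exceptional collection of length $n+1$. The following is their main theorem \cite[Theorem 1.1]{GKMS}, except that in part (3) they also assume that $X$ is Fano.

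\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n$.
\begin{enumerate}
\item For $n=2$, $X$ is a minifold if and only if $X\cong\PP^2$.
\item For $n=3$, $X$ is a minifold if and only if it is $\PP^3$, the quadric $Q^3$, the threefold $V_5$, or a member of the six-dimensional family $V_{22}$.
\item For $n=4$, $X$ is a minifold if and only if $X\cong\PP^4$.
\end{enumerate}
\end{theorem}

On a minifold either $\omega_X$ or $\omega_X^{-1}$ is ample. In \cite{GKMS} the first case is treated one dimension at a time. For surfaces the input is Prasad and Yeung's theorem \cite{PY} that fake projective planes have nonzero first homology, which depends on their uniformization, arithmeticity and classification. For threefolds it is Yau's inequality, and for fourfolds the case is left open. Lin and Zhang \cite[Theorem 9.1]{LZ} have since obtained a result which implies (1), using the formality of a collection with three blocks and the Hochschild cohomology of surfaces.

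We replace these arguments by a single one. A \emph{box product} is an object $p_1^*A\otimes p_2^*B=A\boxtimes B$ of $\Db(X\times X)$, where $A,B\in\Db(X)$ are arbitrary. By a \emph{resolution of the diagonal of length $n$} we mean a sequence of distinguished triangles
\begin{equation}\label{tower}
M_i\to T_i\to T_{i+1}\to M_i[1],\qquad 0\le i\le n,
\end{equation}
in which $T_0=\OO_\Delta$, $T_{n+1}=0$ and every $M_i$ is a box product. An $n$-dimensional minifold has such a resolution.

\begin{theorem}\label{diag}
A smooth complex projective variety of dimension $n\ge1$ with ample canonical bundle has no resolution of the diagonal of length $n$.
\end{theorem}

The proof needs only the K\"unneth formula, duality, and the projective dimension of the residue field of a regular local ring. It follows that every minifold is Fano (Corollary \ref{fano}). This was expected in \cite{GKMS} and is recorded as open by Loginov and Orlov \cite{LO}. For strong collections it is due to Bondal--Polishchuk \cite{BP} and Positselski \cite{Pos}.

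\medskip

In Section 2 we deduce Theorem \ref{main} from Theorem \ref{diag}. For Fano threefolds we rely, exactly as \cite{GKMS} do, on Iskovskikh's list and on the four collections mentioned above. For Fano fourfolds, \cite{GKMS} quote the possible Chern numbers from Wilson \cite{Wi} and Yeung \cite{Ye}, and then eliminate the one unwanted case by a search through a $12\times12$ table over $\F_2$. We derive the Chern numbers from standard general theorems. In place of the search we show that the Euler form modulo $2$ would split as an orthogonal sum, whereas the canonical bundle acts by a single Jordan block.

In Section 3, which is independent of Section 2, we prove Theorem \ref{diag}. No result of \cite{GKMS} is used in either section.

\medskip

The closest precedent for Theorem \ref{diag} is Olander's theorem \cite{Ol} that curves of positive genus have diagonal dimension $2$. It covers the case $n=1$, and its proof also combines the K\"unneth formula with a measure of positivity of box products, namely their slopes. The use of syzygies of the residue field is a variant of the ghost argument behind Rouquier's lower bound for the dimension of a derived category \cite{Ro}. The idea of studying the Euler form and the Serre operator modulo $2$ belongs to \cite{GKMS}. The Riemann--Roch analysis of fourfolds with the Hodge numbers of $\PP^4$ goes back to \cite{Wi,LW,Ye}. The extension used in Lemma \ref{ineq} was studied by Tian \cite{Ti}, and its stability in index one is known; see \cite[Section 6]{GKP} and \cite{Wu}.

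\section{Minifolds}

Varieties are connected, smooth and projective over $\C$, of positive dimension, and functors between derived categories are derived. A sequence $E_0,\dots,E_n$ in $\Db(X)$ is an \emph{exceptional collection} if $\Ext^*(E_i,E_i)=\C$ and $\Ext^*(E_j,E_i)=0$ for $j>i$. It is \emph{full} if it generates $\Db(X)$ as a triangulated category. In that case the classes $e_i=[E_i]$ generate $K_0(X)$, and the Euler form $\chi(E,F)=\sum_k(-1)^k\dim\Ext^k(E,F)$ satisfies
\begin{equation}\label{son}
\chi(e_i,e_i)=1,\qquad \chi(e_j,e_i)=0\quad (j>i).
\end{equation}
So the $e_i$ form a basis of $K_0(X)$ and $\chi$ is unimodular.

The next facts are standard; compare \cite[Section 2]{GKMS} and \cite[Lemma 2.1]{LZZ}.

\begin{proposition}\label{basic}
Let $X$ be a minifold of dimension $n$. Then:
\begin{enumerate}
\item $X$ has a resolution of the diagonal of length $n$.
\item $X$ has the Hodge numbers of $\PP^n$.
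\item The Chern character $\ch\colon K_0(X)\to H^*(X,\Q)$ is injective.
\item $\Pic(X)\cong\Z$ and $\omega_X\not\cong\OO_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The functors $B\mapsto E_i\boxtimes B$ are fully faithful by the K\"unneth formula, and their $n+1$ images form a semiorthogonal decomposition of $\Db(X\times X)$ \cite{Ku11}. Decomposing $\OO_\Delta$ gives \eqref{tower}.

(2) As a Fourier--Mukai kernel, $\OO_\Delta$ acts on $H^*(X,\Q)$ by the identity, and a box product acts by an operator of rank at most one. Since $[\OO_\Delta]=\sum[M_i]$, we get $\dim H^*(X,\Q)\le n+1$. Thus the powers of an ample class form a basis.

(3) If $\ch(x)=0$, then $\chi(-,x)=0$ by Riemann--Roch, so $x=0$.

(4) If a line bundle $L$ has $c_1(L)=0$ in $H^2(X,\Q)$, then $[L]=[\OO_X]$ by (3), and taking determinants gives $L\cong\OO_X$. So $\Pic(X)$ embeds in $H^2(X,\Z)/\mathrm{tors}\cong\Z$. Finally $h^0(\omega_X)=0$ by (2).
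\end{proof}

\begin{corollary}\label{fano}
Every minifold is Fano.
\end{corollary}

\begin{proof}
By Proposition \ref{basic}(4), one of $\omega_X$ and $\omega_X^{-1}$ is ample. By Proposition \ref{basic}(1) and Theorem \ref{diag}, it is not $\omega_X$.
\end{proof}

We turn to the proof of Theorem \ref{main}. All the varieties listed there have full exceptional collections of length $n+1$ \cite{Be,Ka,Or,Ku96} (see also \cite{Ku09}), so we have to show that there are no other minifolds.

\medskip

A minifold of dimension $2$ is a del Pezzo surface with $b_2=1$, hence $\PP^2$.

\medskip

A minifold of dimension $3$ is a Fano threefold with $b_2=1$ and $b_3=0$. By Iskovskikh's classification (\cite{Isk}, \cite[\S12.2]{IP}), these threefolds are $\PP^3$, $Q^3$, $V_5$ and the members of the six-dimensional family $V_{22}$.

\medskip

In dimension $4$ we write $c_i=c_i(T_X)$. Besides Riemann--Roch, the signature theorem and Kodaira--Akizuki--Nakano vanishing, we use three classical facts.
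\begin{itemize}
\item If $\dim X=n$ and $\omega_X^{-1}\cong H^{\otimes r}$ with $H$ ample and $r\ge n+1$, then $X\cong\PP^n$ (Kobayashi--Ochiai \cite{KO}).
\item A vector bundle $W$ of rank $\rho$ which is slope stable with respect to an ample class $H$ satisfies the Bogomolov inequality
\[
\bigl(2\rho\,c_2(W)-(\rho-1)c_1(W)^2\bigr)H^{n-2}\ge0,
\]
and if equality holds then $W\otimes W^\vee$ is flat (\cite{UY}, \cite[Theorem 4.4.7]{Ko}).
\item Fano varieties are simply connected (see \cite{IP}).
\end{itemize}

\begin{lemma}\label{ineq}
Let $X$ be a Fano fourfold whose Picard group is generated by $\OO(1)=\omega_X^{-1}$. Then $5c_1^2c_2>2c_1^4$.
\end{lemma}

\begin{proof}
Since $H^1(X,\Omega^1)\ne0$, there is a nonsplit extension
\[
0\to\Omega^1\to W\to\OO\to0.
\]
Suppose that $W$ is not stable. Then it has a subsheaf of rank $1\le p\le4$ and determinant $\OO(k)$ with $k/p\ge-1/5$, so $k\ge0$. This gives a nonzero section of the middle term of
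\[
0\to\Omega^p(-k)\to(\Lambda^pW)(-k)\to\Omega^{p-1}(-k)\to0 .
\]
But $H^0(\Omega^q(-k))=0$ unless $q=k=0$. Indeed, for $k=0$ this follows from Hodge symmetry and Kodaira vanishing, for $k>0$ and $q<4$ it is Kodaira--Akizuki--Nakano vanishing, and $\Omega^4(-k)=\OO(-k-1)$. So $p=1$, $k=0$, and the section splits the extension, a contradiction.

Thus $W$ is stable, and the Bogomolov inequality gives $10c_1^2c_2\ge4c_1^4$. In case of equality $W\otimes W^\vee$ would be flat, hence trivial. This is impossible because a stable bundle has only scalar endomorphisms.
\end{proof}

For a fourfold with $\chi(\OO_X)=1$, Riemann--Roch says that a line bundle with first Chern class $kc_1$, $k\in\Q$, has Euler characteristic
\begin{equation}\label{hilb}
P(k)=1+\frac{c_1^2c_2}{24}\,k(k+1)+\frac{c_1^4}{24}\,k^2(k+1)^2 .
\end{equation}

\begin{proposition}\label{numbers}
A four-dimensional minifold $X\not\cong\PP^4$ has $c_1^4=225$ and $c_1^2c_2=150$.
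\end{proposition}

\begin{proof}
The lattice $H^4(X,\Z)/\mathrm{tors}$ is unimodular of rank one, and $c_1^4>0$. So it has a generator $g$ with $g^2=1$, and $c_1^2=ag$, $c_2=bg$ for integers $a>0$ and $b$. Put $D=3c_2^2+4c_1^2c_2-c_1^4$. Both $\chi(\OO_X)$ and the signature equal $1$, so the Todd and signature formulas read
\[
D+(c_1c_3-c_4)=720,\qquad D-14(c_1c_3-c_4)=45 .
\]
Hence $D=675$, that is,
\begin{equation}\label{pell}
675=3b^2+a(4b-a)=7b^2-(a-2b)^2 .
\end{equation}
Since $7$ is not a square modulo $5$, both $a$ and $b$ are divisible by $5$.

Let $H$ be the ample generator of $\Pic(X)$. By Corollary \ref{fano}, $\omega_X^{-1}\cong H^{\otimes r}$ with $r\ge1$. If $r\ge2$, then $P(-1/r)=\chi(H^{-1})=0$ by Kodaira vanishing, that is,
\[
24r^4=ab\,r^2(r-1)-a^2(r-1)^2 .
\]
Then $5$ divides $r$, and $X\cong\PP^4$ by Kobayashi--Ochiai.

So $r=1$, and $5b>2a$ by Lemma \ref{ineq}. In particular $4b>a>0$, and \eqref{pell} gives $3b^2<675\le7b^2$. The only positive multiple of $5$ in this range is $b=10$. Then $a=20\pm5$ by \eqref{pell}, and $5b>2a$ leaves $a=15$.
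\end{proof}

The next lemma completes the proof of Theorem \ref{main}.

\begin{lemma}\label{modtwo}
No four-dimensional minifold has $c_1^4=225$ and $c_1^2c_2=150$.
\end{lemma}

\begin{proof}
Suppose that $X$ is one. Let $V=K_0(X)\otimes\F_2\cong\F_2^5$, with the nondegenerate form induced by $\chi$, and let $N$ be multiplication by $[\omega_X^{-1}]-1$. Then $N^5=0$ by Proposition \ref{basic}(3). On the other hand $\chi(\OO,N^4[\OO])=c_1^4$ is odd, so
\begin{equation}\label{jordan}
N^4[\OO]\ne0\quad\text{in }V .
\end{equation}
Therefore the classes $N^i[\OO]$, $0\le i\le4$, form a basis of $V$, and so do the classes $x_i=[\omega_X^{-i}]$, $0\le i\le4$.

We have $\chi(x_i,x_j)=P(j-i)$. By \eqref{hilb}, $P(-k)=P(k-1)$ and
\[
P(0),\dots,P(4)=1,\ 51,\ 376,\ 1426,\ 3876 .
\]
So for $1\le k\le4$ the number $P(k)+P(-k)$ is odd only when $k=2$. For $x=\sum t_ix_i\in V$ this gives
\begin{equation}\label{form}
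\chi(x,x)=\sum t_i^2+t_0t_2+t_2t_4+t_1t_3=q(t_0+t_4,t_2)+q(t_1,t_3),
\end{equation}
where $q(s,t)=s^2+st+t^2$ equals $1$ on every nonzero vector of $\F_2^2$. Hence a vector with $\chi(x,x)=1$ lies in exactly one of the three-dimensional subspaces
\[
U_1=\{t_1=t_3=0\},\qquad U_2=\{t_0+t_4=t_2=0\}.
\]
This applies to the exceptional classes $e_0,\dots,e_4$. If $V_j$ is the span of those lying in $U_j$, then $V=V_1\oplus V_2$ and $\dim V_j\le3$.

For $x\in U_1$ and $y\in U_2$, formula \eqref{form} gives $\chi(x+y,x+y)=\chi(x,x)+\chi(y,y)$, so $\chi(x,y)=\chi(y,x)$. When $x$ and $y$ are two of the $e_i$, one of these values is zero by \eqref{son}, hence both are. Thus each of $V_1,V_2$ is both the left and the right orthogonal of the other. By Serre duality $\chi(x\otimes\omega_X^{-1},y)=\chi(y,x)$, so $N$ preserves $V_1$ and $V_2$. As $N$ is nilpotent and $\dim V_j\le3$, we get $N^3=0$ on $V$. This contradicts \eqref{jordan}.
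\end{proof}

\begin{remark}
Modulo its radical, \eqref{form} is the split quadratic form of rank $4$ over $\F_2$. The separation of its nonsingular vectors into two orthogonal planes is also what makes it the classical exception to the Cartan--Dieudonn\'e theorem.
\end{remark}

\section{Diagonals of canonically polarized varieties}

In this section $X$ has dimension $n\ge1$ and $\omega=\omega_X$ is ample. After localizing at the generic point of the diagonal, we single out a positive part in every box product. Morphisms to $\OO_\Delta$ kill this part, while morphisms from $\OO_\Delta$ land in it. A resolution of length $n$ will turn out to be too short to allow both.

Let $\eta$ be the generic point of $X$ and $K=\C(X)$. The restriction of $A\in\Db(X)$ to $\eta$ is a finite-dimensional graded $K$-vector space $A_\eta=\bigoplus_j\HH^j(A)_\eta$. For $s\in\Z$, let $F^sA_\eta$ be the graded subspace spanned by the images at $\eta$ of all morphisms of sheaves on $X$
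\[
\omega^{t}\to\HH^j(A),\qquad t\ge s,\ j\in\Z .
\]

\begin{lemma}\label{filt}
The decreasing filtration $F$ has the following properties.
\begin{enumerate}
\item $F^sA_\eta=A_\eta$ for $s\ll0$, and $F^sA_\eta=0$ for $s\gg0$.
\item A morphism $A\to B[j]$ maps $F^sA_\eta$ to $F^sB_\eta$.
\item A morphism $B\otimes\omega\to A[j]$ maps $F^sB_\eta\otimes\omega_\eta$ to $F^{s+1}A_\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (2) and (3) are immediate from the definition. For (1), let $\HH$ be a coherent sheaf. Then $\HH\otimes\omega^{-s}$ is globally generated for $s\ll0$, which is the first claim. Also, for $m\gg0$, global generators of $\mathcal{H}om(\HH,\OO_X)\otimes\omega^m$ give a map $\HH\to(\omega^m)^{\oplus l}$ which is injective at $\eta$. For $t>m$ we have $\Hom(\omega^t,\omega^m)=0$, so every map $\omega^t\to\HH$ vanishes at $\eta$.
\end{proof}

Let $R$ be the local ring of $X\times X$ at the generic point $\delta$ of the diagonal. It is regular of dimension $n$, with residue field $(\OO_\Delta)_\delta=K$. We regard graded free $R$-modules as complexes with zero differential. In the derived category of $R$, a morphism from such a module to a complex $C$ is the same as a map of graded modules to $H^*(C)$.

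Write a box product in the form $M=A\boxtimes B^\vee$, where $B^\vee$ is the derived dual. Both projections $\Spec R\to X$ factor through $\Spec K$. Hence, functorially in $A$ and $B$, the localization of $M$ at $\delta$ is the graded free module
\[
M_\delta=(A_\eta\otimes_\C B_\eta^*)\otimes_{K\otimes_\C K}R ,
\]
where $*$ denotes the dual over $K$. Define $M^+\subset M_\delta$ to be the $R$-submodule generated by the subspaces
\[
F^sA_\eta\otimes(F^sB_\eta)^\perp,\qquad s\in\Z .
\]

Choose homogeneous bases $(x_\lambda)$ of $A_\eta$ and $(y_\mu)$ of $B_\eta$ adapted to the filtrations. This means that each basis vector has an integer weight $w$, and $F^s$ is spanned by the vectors of weight at least $s$. The elements $x_\lambda\otimes y_\mu^*$ form a basis of $M_\delta$, and those with $w(x_\lambda)>w(y_\mu)$ form a basis of $M^+$. In particular both $M^+$ and $M_\delta/M^+$ are graded free.

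\begin{lemma}\label{plus}
Let $M=A\boxtimes B^\vee$ and $M'=A'\boxtimes B'^\vee$. The localizations at $\delta$ of morphisms in $\Db(X\times X)$ have the following properties.
\begin{enumerate}
\item A morphism $M\to M'[j]$ maps $M^+$ to $M'^+[j]$.
\item A morphism $M\to\OO_\Delta$ vanishes on $M^+$.
\item A morphism $\OO_\Delta\to M$ factors through $M^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the K\"unneth formula the morphism is a sum of terms $f\boxtimes g^\vee$ with $f\colon A\to A'[k]$ and $g\colon B'\to B[j-k]$. By Lemma \ref{filt}(2), $f$ maps $F^sA_\eta$ to $F^sA'_\eta$ and $g^\vee$ maps $(F^sB_\eta)^\perp$ to $(F^sB'_\eta)^\perp$.

(2) By adjunction the morphism corresponds to a morphism $\Delta^*M=A\otimes B^\vee\to\OO_X$, that is, to some $g\colon A\to B$. At $\delta$ it sends $x\otimes\beta$ to $\pm\beta(g(x))$. This is zero for $x\in F^sA_\eta$ and $\beta\in(F^sB_\eta)^\perp$, by Lemma \ref{filt}(2).

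(3) Call the morphism $\pi$. Since the normal bundle of the diagonal is $T_X$, the dual of $\pi$ is a morphism
\[
\pi^\vee\colon A^\vee\boxtimes B\to\OO_\Delta^\vee\cong\Delta_*\omega^{-1}[-n].
\]
As in (2), it corresponds to some $h\colon B\otimes\omega\to A[-n]$. At $\delta$ it sends $x_\lambda^*\otimes y_\mu$ to
\[
\pm x_\lambda^*\bigl(h(y_\mu\otimes\sigma)\bigr)\,\sigma^{-1},
\]
where $\sigma$ is a generator of $\omega_\eta$. By Lemma \ref{filt}(3), $h(y_\mu\otimes\sigma)$ lies in $F^{w(y_\mu)+1}A_\eta$. So if $w(x_\lambda)\le w(y_\mu)$, the restriction of $\pi^\vee_\delta$ to the free summand generated by $x_\lambda^*\otimes y_\mu$ is zero. Dualizing again, the component of $\pi_\delta$ in the summand generated by $x_\lambda\otimes y_\mu^*$ is zero. The remaining summands make up $M^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
Suppose that a resolution \eqref{tower} exists. Write each $M_i$ as $A_i\boxtimes B_i^\vee$, localize at $\delta$, and drop the subscript $\delta$. Thus $T_0=K$.

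Choose exact sequences of $R$-modules
\begin{equation}\label{syz}
0\to Z_{i+1}\to L_i\to Z_i\to0,\qquad 0\le i<n,
\end{equation}
with $Z_0=K$ and $L_i$ free of finite rank. Let $\partial_i\colon Z_i[i]\to Z_{i+1}[i+1]$ be the connecting morphisms. Their composite
\[
\theta=\partial_{n-1}\circ\dots\circ\partial_0\in\Ext^n_R(K,Z_n)\cong\Ext^1_R(Z_{n-1},Z_n)
\]
is, up to sign, the class of the last sequence \eqref{syz}. That sequence does not split, because $K$ has projective dimension $n$. So $\theta\ne0$.

We construct morphisms $u_i\colon T_i\to Z_i[i]$, $0\le i\le n$, such that
\begin{itemize}
\item[(a)] the composite $K=T_0\to T_i\to Z_i[i]$ is $\partial_{i-1}\circ\dots\circ\partial_0$;
\item[(b)] the composite $M_i^+\to T_i\to Z_i[i]$ is zero.
\end{itemize}
Take $u_0=\mathrm{id}$; then (b) is Lemma \ref{plus}(2). Suppose that $u_i$ is given and $i<n$. Since $M_i/M_i^+$ is graded free and $L_i\to Z_i$ is surjective, (b) lets us lift $M_i\to T_i\to Z_i[i]$ to a morphism $v\colon M_i\to L_i[i]$ which vanishes on $M_i^+$. Complete $(v,u_i)$ to a morphism of distinguished triangles:
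\[
\begin{array}{ccccccc}
M_i&\longrightarrow&T_i&\longrightarrow&T_{i+1}&\longrightarrow&M_i[1]\\[3pt]
\big\downarrow{\scriptstyle v}&&\big\downarrow{\scriptstyle u_i}&&\big\downarrow{\scriptstyle u_{i+1}}&&\big\downarrow{\scriptstyle v[1]}\\[3pt]
L_i[i]&\longrightarrow&Z_i[i]&\overset{\partial_i}{\longrightarrow}&Z_{i+1}[i+1]&\longrightarrow&L_i[i+1].
\end{array}
\]
The middle square gives (a) for $u_{i+1}$. By Lemma \ref{plus}(1), the composite $M_{i+1}\to T_{i+1}\to M_i[1]$ maps $M_{i+1}^+$ to $M_i^+[1]$, where $v[1]$ vanishes. By the right square, the morphism $M_{i+1}^+\to Z_{i+1}[i+1]$ therefore becomes zero in $L_i[i+1]$. Since $M_{i+1}^+$ is graded free and $Z_{i+1}\to L_i$ is injective, this morphism is itself zero. This is (b) for $u_{i+1}$.

Finally, $M_n\to T_n$ is an isomorphism already on $X\times X$, because $T_{n+1}=0$. So the morphism $T_0\to T_n$ factors through $M_n^+$ by Lemma \ref{plus}(3). Now (a) and (b) for $i=n$ give $\theta=0$, a contradiction.
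\end{proof}

\end{document}
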